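\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\bas}{\mathrm{bas}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\St}{St}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
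\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Monodromy of central leaves on exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reduction modulo $p$ of a Shimura variety is partitioned into central
leaves; attached to each leaf $C_b$ is a compact $p$-adic group $\Gamma_b$
and a representation $\pi_1(C_b)\to\Gamma_b$. Suppose that the derived group
of the Shimura datum is simply connected, $\Q$-simple and not of type $A$,
and that $p$ is large. We show that every non-basic leaf in a connected
component is irreducible, and that its representation is surjective. This
establishes the irreducibility of Igusa varieties and the discrete part of
the Hecke orbit conjecture for Shimura varieties of type $E_6$, of type
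$E_7$ and of mixed type $D$.
\end{abstract}

\maketitle

\section{Introduction}

Given a Shimura datum $(G,X)$, let $G'$ be the derived group of $G$, and
write $\det\colon G\to D=G/G'$ for the quotient map. We assume throughout
that $G'$ is simply connected and $\Q$-simple, and that the center of $G$ has
the same split rank over $\Q$ as over $\R$. (Every $\Q$-simple adjoint datum
is the adjoint of such a datum.) Fix a neat compact open subgroup
$\KK_0\subset G(\A_f)$. If $p$ is a large prime, then
$\KK_0=\KK_0^pG(\Z_p)$ for a reductive model of $G$ over $\Z_p$. By a
\emph{level} we mean an open subgroup $\KK=\KK^pG(\Z_p)$ of $\KK_0$.

Let $k=\overline{\F}_p$, $W=W(k)$ and $L=W[1/p]$, with Frobenius $\sigma$,
and embed the reflex field in $L$. By work of Bakker, Shankar and Tsimerman
\cite{BST} and of Madapusi and Youcis \cite{MY}, for large $p$ the Shimura
variety of level $\KK$ has a canonical smooth model $\sS_\KK$ over $W$. Let
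$S$ be a connected component of its special fiber, and set $K=G'(W)$. Once a
trivialization of the determinant is fixed (Section \ref{ssmodels}), each
$x\in S(k)$ has a Frobenius element $b_x\in K\mu(p)K$, well defined up to
$\sigma$-conjugation by $K$. Here $\mu$ is a minuscule cocharacter
determined by $X$. For the Siegel datum, $b_x$ describes the Dieudonn\'e
module of a principally polarized $p$-divisible group.

\begin{definition}\label{defleaf}
For $b\in K\mu(p)K$, the \emph{central leaf} $C_b\subset S$ is the locus
where $b_x$ is $\sigma$-conjugate to $b$ under $K$. We set
$\Gamma_b=\{g\in K: gb\sigma(g)^{-1}=b\}$. We say that $b$ is \emph{basic}
if all slopes of $\Ad(b)\sigma$ on $\Lie G'_L$ are zero.
\end{definition}

Identifications of $b_x$ with $b$ form a $\Gamma_b$-torsor over $C_b$, the
Igusa variety. It gives a representation
\begin{equation}\label{eqmono}
\rho_b\colon \pi_1(C_b)\longrightarrow \Gamma_b,
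\end{equation}
the monodromy of the leaf. If $b$ is basic, then $C_b$ is finite. Otherwise
one expects that $C_b$ is irreducible and that $\rho_b$ is surjective.

For ordinary elliptic curves this is a theorem of Igusa \cite{Igusa}. Hida
\cite{Hida} treated the ordinary locus in PEL types $A$ and $C$, and Chai and
Oort \cite{CO} treated all leaves of Siegel modular varieties. The most
general results concern data of Hodge type. They are due to van Hoften and
Xiao \cite{vHX}, under a mild condition on $b$, and to Kret and Shin
\cite{KS}. Both proofs depend on $p$-isogenies of abelian varieties. The
first uses Honda--Tate theory, and the second counts points on Igusa
varieties. Shimura varieties of types $E_6$, $E_7$ and mixed type $D$ do not
parametrize abelian varieties. Their leaves are known to be nonempty
\cite{MY}, but to our knowledge neither the components of these leaves nor
their monodromy have been determined.

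We prove the following.

\begin{theorem}\label{thmain}
Suppose that $G'$ is not of type $A$, and that $p$ is sufficiently large in
terms of $(G,X,\KK_0)$. Then for every level $\KK$, every component $S$ and
every non-basic $b\in K\mu(p)K$, the leaf $C_b$ is irreducible and $\rho_b$
is surjective.
\end{theorem}

(Data of type $A$ are of abelian type. The bound on $p$, like the one in
\cite{BST,MY}, comes from spreading out and is not effective.)

For applications to Hecke orbits one works with the whole special fiber, and
with a coarser notion of leaf.

\begin{definition}\label{defcoarse}
A \emph{coarse leaf} is the locus in $\sS_{\KK,k}$ where $b_x$ lies in a
given $G(W)$-$\sigma$-conjugacy class.
\end{definition}

The Hecke orbit conjecture of Chai and Oort \cite[Conj.\ 3.2]{ChaiICM}
predicts that a prime-to-$p$ Hecke orbit is dense in its coarse leaf. Its
discrete part asserts that the orbit meets every irreducible component. For
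Hodge type, the discrete part is proved in \cite{KS}, and the remaining
continuous part is the subject of \cite{DvH}. We do not consider the
continuous part here.

\begin{theorem}\label{thhecke}
Let $(G,X)$ and $p$ be as in Theorem \ref{thmain}.
\begin{enumerate}
\item The prime-to-$p$ Hecke orbit of any $x\in\sS_\KK(k)$ meets every
irreducible component of the coarse leaf through $x$.
\item Every Ekedahl--Oort stratum of $S$ which is not contained in the basic
locus is irreducible.
\end{enumerate}
\end{theorem}

Part (b) extends results of Ekedahl and van der Geer \cite{EvdG} and of van
Hoften \cite{vH}.

Section two collects what we need about integral models, and shows that a
Hecke-stable subvariety meets the boundary in codimension at least two. In
section three we suppose that $b$ is basic, and prove that Hecke operators
have dense orbits on the Igusa variety. In place of isogenies we use the
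one-dimensional Ekedahl--Oort strata, which give actions of parahoric
subgroups. Section four treats arbitrary $b$ by means of a local theorem on
monodromy around the basic locus, which we extract from the charts of Fargues
and Scholze. Theorem \ref{thhecke} is deduced in section five, and an
appendix supplies a lemma on parahoric subgroups.

\section{Background on Shimura varieties}

From now on $G'$ is not of type $A$, and $p\ge5$ is large. Let $d=\dim X$.

\subsection{Shtukas, truncations and strata}\label{ssshtukas}

Let $R$ be a perfect $k$-algebra. By a \emph{shtuka} over $R$ we mean a
$G$-torsor over $W(R)$ with a Frobenius of relative position $\mu$, together
with an identification of the induced $D$-object with the one defined by
$\mu(p)$. Over an algebraically closed field $F$, where we again write $K$
for $G'(W(F))$, a shtuka is given by some $b\in K\mu(p)K$, and isomorphisms
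are $\sigma$-conjugations by $K$. We may always take $b\in K\mu(p)$.
Isomorphisms then lie in
\[
\Theta=\{h\in K:\mu(p)\sigma(h)\mu(p)^{-1}\in K\},
\]
a connected subgroup of codimension $d$ in $K$. Let $K_n\subset K$ be the
kernel of reduction modulo $p^n$.

Gardner and Madapusi \cite{GM} construct stacks $\BT_n^{G}$ of $n$-truncated
\emph{apertures}, which play the role of truncated Barsotti--Tate groups. If
the cocharacter is central, then $\BT_n^G$ is, over $W$, the classifying stack
of $G(\Z/p^n)$. Let $\cB_n$ be the fiber of $\BT^G_{n,k}\to\BT^D_{n,k}$ over
the point defined by $\mu(p)$. We use the following results of \cite{GM}.
\begin{itemize}
\item The stack $\cB_n$ is smooth of finite type and of dimension zero, with
affine diagonal.
\item If $R$ is perfect, then $\varprojlim\cB_n(R)$ is the groupoid of shtukas
over $R$.
\item The perfection of $\cB_n$ is the quotient of $K_n\backslash K\mu(p)$ by
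a finite-dimensional quotient $\Theta_n$ of $\Theta$, and
$\Theta=\varprojlim\Theta_n$.
\end{itemize}
Let $\Aut_n(b)$ be the automorphism group of $b$ in $\cB_n$. Let $e(b)$ be
minus the sum of the negative slopes of $\Ad(b)\sigma$, so that $e(b)=0$
exactly when $b$ is basic. The next lemma is standard for $p$-divisible
groups.

\begin{lemma}\label{lemtrunc}
There is an $n_0$ such that the following hold for all $n\ge n_0$ and all
$b\in K\mu(p)$ over any algebraically closed field $F\supset k$.
\begin{enumerate}
\item Every element of $K_nb$ is isomorphic to $b$.
\item The orbit of $b$ in $K_n\backslash K\mu(p)$ has codimension $d-e(b)$.
\item The map $\Gamma_b\to\pi_0(\Aut_n(b))$ is surjective. For $m\gg n$, the
groups $\Aut_m(b)(F)$ and $\Gamma_b$ have the same finite image in
$\Aut_n(b)(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varphi=\Ad(b)\sigma$. In the Lie algebra choose a lattice
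$\Lambda=\Lambda_-\oplus\Lambda_0\oplus\Lambda_+$, adapted to the signs of
the slopes, with $\varphi\Lambda_-\supset\Lambda_-$,
$\varphi\Lambda_0=\Lambda_0$ and $\varphi\Lambda_+\subset\Lambda_+$. Set
$\Lambda'=\Lambda+\varphi\Lambda$. Then $\Lambda'/\Lambda$ has length $e(b)$,
and $1-\varphi\colon\Lambda\to\Lambda'$ is surjective. After scaling by a
power of $p$, we have $[\Lambda',\Lambda']\subset p\Lambda$, and
$A=\exp\Lambda$ and $A'=\exp\Lambda'$ are subgroups of $\Theta$. Successive
approximation gives
\begin{equation}\label{eqlang}
\{h\varphi(h)^{-1}:h\in A\}=A'.
\end{equation}
Only finitely many $\sigma$-conjugacy classes of $G$ meet $K\mu(p)$. By
\cite{RZ}, $b$ is carried to a fixed representative of its class by an
element of a fixed bounded set. We may therefore arrange that
$A'\supset K_{n_0}$ with $n_0$ independent of $b$ and $F$. This proves (a).

The stabilizer of $K_nb$ is
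$\St_n=\{h\in\Theta:h\varphi(h)^{-1}\in K_n\}$. By \eqref{eqlang} it is
contained in $A\Gamma_b$, which is a finite union of cosets of $A$. So the
$\Theta$-orbit has dimension $\dim\Theta/A+\dim A'/K_n$, and its codimension
is $\dim K/\Theta-\dim A'/A=d-e(b)$.

By (a), $\St_n$ acts transitively on the connected variety
$K_m\backslash K_nb$, so $\St_m$ meets every component of $\St_n$. Now scale
$\Lambda$ further, so that $A$ has trivial image in $\Theta_n$. For $m\gg n$
we have $\St_m\subset A\Gamma_b$, and (c) follows.
\end{proof}

Thus for $n\ge n_0$ it makes sense to call a point of $\cB_n$ basic. The
basic points form a closed subset \cite{RR}.

Fix a Borel pair of $G_{\Z_p}$ whose torus $T_0$ contains the image of $\mu$.
Let $\mathsf W$ be the Weyl group and $\cI\subset K$ the Iwahori subgroup. The
double coset $\mathsf W\mu(p)\mathsf W$ in the extended affine Weyl group has a
unique element of length zero. Represent it by $\tau=\dot w\mu(p)$, where
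$\dot w\in K$ normalizes $T_0$ and is trivial in each factor of $G'$
centralized by $\mu$. The element $\tau$ is basic.

The Ekedahl--Oort strata are the fibers of the smooth map from $\cB_1$ to the
stack of $G$-zips. They are indexed by those $w\in\mathsf W\mu(p)\mathsf W$ which
have minimal length in $\mathsf Ww$. The stratum of $w$ consists of the shtukas
isomorphic to an element of $\cI w\cI$; it is smooth, of codimension $d-l(w)$
\cite{Vie,PWZ}, \cite[\S6]{HR}. By Lang's theorem, the stratum of $\tau$ is a
single isomorphism class.

\subsection{Integral models and compactifications}\label{ssmodels}

For large $p$, Madapusi and Youcis prove the following \cite[\S1]{MY}.
\begin{itemize}
\item The model $\sS_{\KK_0}$ is the one obtained by spreading out, and each
$\sS_\KK$ is finite \'etale over it. The models are functorial, and
$G(\A_f^p)$ acts on the tower.
\item The $p$-adic completion of $\sS_\KK$ carries an aperture whose \'etale
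realization is the canonical $G(\Z_p)$-local system. The resulting map to
$\varprojlim\BT_n^G$ is formally \'etale, and the map to each $\BT_n^G$ is
smooth.
\item \'Etale realization is fully faithful over normal flat bases. In
particular the aperture is $G(\A_f^p)$-equivariant, and is compatible with
$\det$.
\item A point over a finite extension of $L$ has good reduction if the local
system is potentially crystalline there.
\end{itemize}

The induced $D$-aperture comes from the zero-dimensional Shimura variety of
$D$, and so is constant on $S$. A \emph{trivialization of the determinant} is
an identification of it with the object defined by $\mu(p)$. Fix one. We
obtain smooth maps $S\to\cB_n$, and write $\cE_x$ for the shtuka at a point
$x$. For $n\ge n_0$ we have
\[
C_b=S\times_{\cB_n}B\Aut_n(b),\qquad\text{and we set}\qquad
\Ig_{b,n}=S\times_{\cB_n}B\Aut_n(b)^\circ .
\]
By Lemma \ref{lemtrunc}, $C_b$ is smooth of pure dimension $e(b)$, and the
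finite \'etale covers $\Ig_{b,n}\to C_b$ form in the limit the
$\Gamma_b$-torsor which defines \eqref{eqmono}.

The Ekedahl--Oort stratum $S_w\subset S$ is smooth of pure dimension $l(w)$.
Let $\omega$ be the canonical bundle. By formal \'etaleness and the
Grothendieck--Messing theory of \cite{GM}, $\omega$ is the determinant of the
top step of the Hodge filtration on the adjoint bundle. The corresponding
character is ample in the sense of Goldring and Koskivirta, and it is
orbitally $p$-close because $p$ is large. By \cite[Thm.\ 3.2.3]{GK}, some
positive power of $\omega$ therefore has a section $h_w$ on $\overline{S_w}$
whose nonvanishing locus is $S_w$.

Next, spread out the Baily--Borel compactification at level $\KK_0$, together
with a smooth projective toroidal compactification \cite{Pink}. For large $p$
we obtain a map $\sT\to\sS^*_{\KK_0}$ of projective $W$-schemes with the
following properties. The scheme $\sS_{\KK_0}^*$ is normal, its boundary has
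codimension at least two, and a power of $\omega$ extends to an ample line
bundle on it. The boundary of $\sT$ is a relative strict normal crossings
divisor. Each boundary stratum $B$ of $\sS_{\KK_0}^*$ is smooth over $W$, and
its preimage is a union of strata of $\sT$ whose closures in that preimage are
smooth over $B$. Let $\sS^*_\KK$ be the normalization of $\sS^*_{\KK_0}$ in
$\sS_\KK$. By normality it equals
$\operatorname{Proj}\bigoplus_mH^0(\sS_\KK,\omega^m)$. Hence the Hecke
operators extend to these compactifications, compatibly with $\omega$.

\begin{lemma}\label{lemcompact}
\begin{enumerate}
\item For every level $\KK$, specialization identifies the geometric
connected components of the two fibers of $\sS_\KK$.
\item Let $\tilde z\in B(W)$ lift $z\in B(k)$. For every level $\KK$,
specialization is a bijection from the geometric points of $\sS_\KK^*$ above
$\tilde z_{\overline L}$ to those above $z$.
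\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sT'$ be the normalization of $\sT$ in $\sS_\KK$. The generic points of
the boundary have characteristic zero. So by Abhyankar's lemma
\cite[XIII, \S5]{SGA1}, $\sT'$ is \'etale locally a quotient of a cover which
extracts prime-to-$p$ roots of the boundary equations. Thus $\sT'$ is proper
and flat over $W$ with geometrically normal fibers, which gives (a).

For the same reason, the reduced preimage in $\sT'$ of a closed stratum over
$B$ is \'etale locally the product of $B$ and a toric variety. The connected
components of its geometric fibers therefore form a finite \'etale cover of
$B$. An intersection of closed strata is a union of closed strata, so the same
is true for the whole preimage of $B$. By Zariski's connectedness theorem, the
components of the fiber of $\sT'$ over a geometric point of $B$ are the points
of $\sS_\KK^*$ above it.
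\end{proof}

\subsection{Hecke varieties}\label{sshecke}

By weak approximation for the variety of maximal tori, there is a maximal
$\Q$-torus $T\subset G$ such that $T'=T\cap G'$ is anisotropic over $\R$ and
over $\Q_p$. Fix a prime $\ell\ne p$ such that $T$ splits over $\Q_\ell$. Let
$H$ be the group of $\Q_\ell$-points of one simple factor of $G'_{\Q_\ell}$.
This factor is split and simply connected, of rank at least two, and every
proper normal subgroup of $H$ is finite and central.

Our theorems at one level imply the same statements at any larger level. We
may thus assume that $\KK=\KK^H\times H_0$, where $H_0\subset H$ is an open
pro-$\ell$ subgroup and $\KK^H$ centralizes $H$. Shrinking $H_0$ produces an
$H_0$-torsor $S_\infty\to S$. By strong approximation and Lemma
\ref{lemcompact}(a), $S_\infty$ is connected and stable under $H$. Being
perfect, $H$ preserves the trivialization of the determinant.

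\begin{definition}
A \emph{Hecke variety} is a normal scheme $Z$, finite over $S$, with an action
of $H$ on $Z_\infty=Z\times_SS_\infty$ which lifts the action on $S_\infty$ and
extends that of $H_0$.
\end{definition}

Examples are the normalization of $\overline{S_w}$, the normalization of the
basic locus, and the pullback of a normal stack which is finite over $\cB_n$.
Let $Z^*$ be the normalization of $\sS^*_{\KK,k}$ in $Z$, and let $Z^*_\infty$
be the limit of these compactifications as $H_0$ shrinks. Then $H$ acts on
$Z^*_\infty$. The following lemma is a variant of a result of Chai
\cite{ChaiMono}.

\begin{lemma}\label{lemdichotomy}
Let $Z$ be a Hecke variety. The stabilizer of a connected component of
$Z_\infty$ is either $H$ or a cocompact lattice in $H$.
\end{lemma}

\begin{proof}
The stabilizer is closed, and it is cocompact because $\pi_0(Z)$ is finite.
For $H_1\subset H_0$ open, give a component of $Z_\infty/H_1$ the mass
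$\operatorname{vol}(H_1)\cdot\delta$, where $\delta$ is the $\omega$-degree of
its compactification. This defines a finite $H$-invariant measure on
$\pi_0(Z_\infty)$ which is positive on each orbit. So the stabilizer has finite
covolume, and it is Zariski dense by the Borel density theorem
\cite[II, \S4]{Mar}. Its Lie algebra is then an ideal, so it is discrete or
open. In the second case it has finite index, and equals $H$.
\end{proof}

\begin{lemma}\label{lemboundary}
Let $Z$ be a Hecke variety. Each $k$-point of $Z_\infty^*\smallsetminus Z_\infty$
is fixed by the unipotent radical of a proper parabolic subgroup of $H$.
Moreover, $Z^*\smallsetminus Z$ has codimension at least two in each component
of $Z^*$.
\end{lemma}

\begin{proof}
Let $z'$ be such a point, and let $z$ be its image in the tower of
compactified Shimura varieties. By Lemma \ref{lemcompact}(b), $z$ is the
specialization of a boundary point in characteristic zero which has the same
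stabilizer $H_z$ in $H_0$. Over $\mathbb C$ that point has the form $[\xi,g]$,
where $g\in G(\A_f)$ and $\xi$ lies in the rational boundary component of a
proper parabolic $\mathsf P\subset G$. The rational points of the unipotent
radical $\mathsf N$ of $\mathsf P$ fix $\xi$, and they are dense in
$\mathsf N(\A_f)$. Therefore $N=H\cap g^{-1}\mathsf N(\A_f)g$ fixes $[\xi,g]$,
and hence $z$. Since $G'$ is $\Q$-simple, $N$ is the unipotent radical of a
proper parabolic subgroup of $H$. Since the stabilizer of $\xi$ in $G(\Q)$ lies
in $\mathsf P$, the group $H_z$ normalizes $N$.

The group $M=NH_z$ acts on the fiber of $Z^*_\infty$ over $z$, and $H_z$ has
finitely many orbits there. So the stabilizer $M'\subset M$ of $z'$ is closed
and cocompact. Write $M$ as an increasing union of compact open subgroups
$M_i$. The images of the groups $M'\cap M_i$ form an increasing chain of closed
subgroups of the compact $\ell$-adic Lie group $M/N$, and such a chain is
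stationary. Thus $M'=(M'\cap M_i)(M'\cap N)$ for some $i$, and $M'\cap N$ is
cocompact in $N$. A unipotent $\ell$-adic group has no proper closed cocompact
subgroup, so $N$ fixes $z'$.

Suppose that the boundary of $Z^*$ contains a divisor, and take $z'$ above a
general point of it. There both $Z^*$ and the divisor are smooth, so by
Abhyankar's lemma the stabilizer of $z'$ in the pro-$\ell$ group $H_0$ is
procyclic. But it contains $N\cap H_0$, which has dimension at least two.
\end{proof}

\begin{lemma}\label{lemproper}
\begin{enumerate}
\item A Hecke variety whose image lies in a single Ekedahl--Oort stratum has
dimension zero.
\item The basic locus of $S$ is projective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The section $h_w$ trivializes a power of $\omega$ on $Z$, and hence on
$Z^*$ by Lemma \ref{lemboundary}. This bundle is ample.

(b) Let $Z$ be the normalization of the basic locus, and suppose that a
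component $Z^0$ of $Z_\infty$ has a boundary point. By Lemmas
\ref{lemdichotomy} and \ref{lemboundary}, $Z^0$ is stable under $H$. The leaf
through a geometric generic point of $Z^0$ is finite, so the stabilizer of that
geometric point is cocompact in $H$. It acts trivially on $Z^0$. The kernel of
the action on $Z^0$ is therefore an infinite normal subgroup, so it is all of
$H$. This is absurd, since $H_0$ acts freely.
\end{proof}

\section{A special case}

Here we treat the basic leaves. For a shtuka $\cE$ over a perfect ring $R$,
let
\[
\Phi(\cE)=\{(x,\iota): x\in S_\infty(R),\ \iota\colon\cE_x\xrightarrow{\sim}\cE\}.
\]
This set carries commuting actions of $H$ and $\Aut(\cE)$. Let $b$ be a basic
shtuka over $k$. The quotient of $\Phi(b)$ by $H_0\times\Gamma_b$ is the finite
set $C_b(k)$. So we obtain a profinite set
\[
Q(b)=\varprojlim_U\ \Phi(b)/(H\times U),
\]
where $U$ runs over the open subgroups of $\Gamma_b$. If $(x,\iota)\in\Phi(b)$,
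then the stabilizer $\Delta_x\subset H$ of $x$ is a cocompact lattice. It acts
on $\cE_x$, and so maps to $\Gamma_b$; let $\overline{\Delta}_x$ be the closure
of its image. The $\Gamma_b$-orbit of $(x,\iota)$ in $Q(b)$ is open, and is
isomorphic to $\Gamma_b/\overline\Delta_x$.

\begin{lemma}\label{lembasic}
If $b$ is basic, then $Q(b)$ has exactly one point. Equivalently, $C_b$ is
nonempty, its preimage in $S_\infty$ is a single $H$-orbit, and
$\overline\Delta_x=\Gamma_b$.
\end{lemma}

In Section \ref{ssskeleton} we join the points of $C_\tau$ by one-dimensional
strata. In Section \ref{ssfamilies} we show that $\Phi$ is constant in
families, which reduces the problem to $b=\tau$. The two facts together give a
transitive action on $Q(\tau)$ of a group generated by parahoric subgroups
(Section \ref{ssparahoric}). A special point then shows that $Q(\tau)$ is
finite (Section \ref{ssspecial}), and such actions on a finite set are trivial.

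\subsection{Strata of dimension at most one}\label{ssskeleton}

For Siegel varieties the next result is due to Oort \cite{Oort}. We follow the
argument of Wedhorn and Ziegler \cite[\S6]{WZ}, with Lemma \ref{lemboundary}
in place of an extension of the strata to the boundary.

\begin{lemma}\label{lemskeleton}
Let $S'$ be $S$ or, if $S$ is projective, any connected finite \'etale cover of
$S$. Then $S'_\tau$ is nonempty. Any two of its points are joined by a chain of
closures of components of one-dimensional Ekedahl--Oort strata, in which
consecutive curves meet in $S'_\tau$.
\end{lemma}

\begin{proof}
Let $S'_{\le m}$ be the union of the strata of dimension at most $m$. Let $Z$
be the closure of a component of $S'_w$, where $l(w)=m\ge1$, and let $Z^*$ be
its normalized compactification. By Lemma \ref{lemboundary}, $h_w$ extends to
$Z^*$. Its zero locus is a nonempty ample divisor with no component in the
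boundary. Each component of this divisor lies over the closure of a component
of a stratum of dimension $m-1$. By Lemma \ref{lemboundary} again, it meets the
boundary in dimension at most $m-3$. If $m\ge2$, then an ample divisor on $Z^*$
remains connected after removal of a closed set of dimension less than $m-2$
\cite[XIII, \S2]{SGA2}. Therefore $Z\cap S'_{\le m-1}$ is nonempty, and it is
connected if $m\ge2$.

Distinct $Z$ of dimension $m$ meet only inside $S'_{\le m-1}$. So for $m\ge2$,
a disconnection of $S'_{\le m-1}$ would extend to one of $S'_{\le m}$. Since
$S'_{\le d}=S'$ is connected, so is $S'_{\le1}$.
\end{proof}

\subsection{Families of basic shtukas}\label{ssfamilies}

\begin{lemma}\label{lemtransport}
Let $V\supset k$ be a valuation ring with algebraically closed fraction field
$F$ and residue field $k$. Let $\cE$ be a shtuka over $V$ whose fibers are
basic. Then both maps
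$\Phi(\cE_F)\leftarrow\Phi(\cE)\rightarrow\Phi(\cE_k)$ are bijective.
\end{lemma}

\begin{proof}
Let $(x,\iota)\in\Phi(\cE_F)$. By Lemma \ref{lemproper}(b), $x$ extends to a
$V$-point of the basic locus. The $G$-isocrystals of $\cE_x$ and $\cE$ are
constant over $V$, and have the same isomorphisms over $V$ as over $F$
\cite[Thm.\ I.2.1]{FS}. So $\iota$ extends as an isomorphism of isocrystals.
It matches the two torsors over $W(V)$, because it does so over $W(F)$ and the
affine Grassmannian is separated. Thus the first map is bijective.

The schemes $\Spec V\times_{\cB_n}(S_\infty/H_1)$, for $n\ge1$ and $H_1\subset
H_0$ open, are smooth over $V$ and have affine transition maps. Let $Z$ be the
perfection of their limit. The local ring of $Z$ at a point of $\Phi(\cE_k)$ is
a filtered colimit of domains containing $V$, so it is a domain containing $V$.
By Lemma \ref{lemtrunc}, the generic fiber of $Z$ is the profinite set
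$\Phi(\cE_F)$. Hence exactly one point of $\Phi(\cE_F)$ specializes to the
given point. By the first paragraph, its closure in $Z$ is a section.
\end{proof}

Put $\varphi_\tau=\Ad(\tau)\sigma$, and let $J$ be its group of fixed points in
$G'(L)$. This is the group of $\Q_p$-points of an inner form of $G'$. Write
$G'_{\Z_p}=G_1\times G_2$, where $G_2$ is the product of the $\Q_p$-simple
factors centralized by $\mu$. Correspondingly $J=J_1\times G_2(\Q_p)$ and
$\Gamma_\tau=\Gamma_1\times G_2(\Z_p)$. Consider the affine Deligne--Lusztig
variety
\[
X_\mu=\{g\in G_1(L)/G_1(W): g^{-1}\tau\sigma(g)\in K\mu(p)K\}.
\]
It carries a tautological shtuka $\cE$, which is equivariant for
$J_1\times G_2(\Z_p)$. Every basic $b$ is a fiber of $\cE$. Indeed, $b$ is
$\sigma$-conjugate to $\tau$ under $G(L)$, hence under $G'(L)$ by Kneser's
vanishing theorem, and Lang's theorem takes care of the factor $G_2$. Since
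$\tau$ is basic and $\mu$ is noncentral in each simple factor of $G_1$, a
theorem of Chen, Kisin and Viehmann \cite[Thm.\ 1.1]{CKV} shows that $X_\mu$ is
connected.

\begin{lemma}\label{lemreduce}
If $b$ is basic, then $Q(b)$ is homeomorphic to $Q(\tau)$.
\end{lemma}

\begin{proof}
It suffices to compare the fibers of $\cE$ at two points $y,y'$ of an
irreducible curve $Y\subset X_\mu$. Choose valuation rings of
$\overline{k(Y)}$ centered at $y$ and at $y'$. Lemma \ref{lemtransport} gives a
bijection $\Phi(\cE_y)\cong\Phi(\cE_{y'})$. It is equivariant for $H$, and for
an open subgroup of $J$ which fixes $Y$ pointwise.
\end{proof}

\subsection{Construction of parahoric actions}\label{ssparahoric}

The automorphism $\varphi_\tau$ preserves $\cI_1=\cI\cap G_1(L)$, and permutes
the nodes of the affine Dynkin diagram of $G_{1,L}$. For an orbit $o$ of nodes,
let $\cP_o\supset\cI_1$ be the parahoric subgroup of type $o$. Set
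$I=\cI_1\cap J_1$ and $P_o=\cP_o\cap J_1$.

The one-dimensional Ekedahl--Oort strata are the $S_{s\tau}$, where $s$ is the
affine node of an absolutely simple factor in which $\mu$ is noncentral. Let
$\Sigma$ be the set of these nodes. If $s$ is the affine node of a factor
centralized by $\mu$, then $\varphi_\tau^{-1}(s)=\sigma^{-1}(s)$ is again an
affine node. It follows that an orbit $o$ either meets $\Sigma$ or contains no
affine node. In the second case $P_o\subset\Gamma_1$. The group $\Gamma_1$ is
generated by $I$ and the $P_o$ of this second kind.

Suppose that $s\in\Sigma$ has orbit $o$. The nodes in $o$ are special. Outside
type $A$ no two special nodes are adjacent, so $\cP_o/\cI_1$ is a product of
projective lines, which $\varphi_\tau$ permutes cyclically. In this product the
subvariety
\[
Y_s=\{g\in\cP_o/\cI_1: g^{-1}\varphi_\tau(g)\in\cI_1\cup\cI_1s\cI_1\}
\]
is defined by the condition that each coordinate other than the one at $s$ be
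the Frobenius of its predecessor. So $Y_s$ is the perfection of $\PP^1$. It
maps $P_o$-equivariantly to $X_\mu$, and we pull $\cE$ back to it. The fiber of
$\cE$ is isomorphic to $\tau$ at the points of $P_o/I$, and lies in the stratum
$s\tau$ elsewhere. By Lang's theorem for $\cP_o$, every shtuka in that stratum
over an algebraically closed field is a fiber of $\cE$.

\begin{lemma}\label{lemaction}
Each $s\in\Sigma$ determines an action of the corresponding group $P_o$ on
$\Phi(\tau)$. It extends the action of $I$, and commutes with
$H\times G_2(\Z_p)$. For any open normal subgroup $U_2\subset G_2(\Z_p)$, these
actions and that of $H_0\times\Gamma_1\times U_2$ generate a transitive group
of permutations of $\Phi(\tau)$.
\end{lemma}

\begin{proof}
Let $F=\overline{k(Y_s)}$. The Galois group of $k(Y_s)$ acts continuously on
$\Phi(\cE_F)$. By Lemma \ref{lemtransport}, all inertia groups act trivially.
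Since $\PP^1$ is simply connected, the whole Galois group acts trivially. We
thus obtain canonical bijections
\[
\Phi(\cE_F)=\Phi(\cE_{k(Y_s)})\xrightarrow{\ \sim\ }\Phi(\cE_y),\qquad y\in Y_s(k).
\]
Now $P_o$ acts on $(Y_s,\cE)$, and hence on the left-hand side. Taking for $y$
the base point, we get the required action on $\Phi(\tau)$.

Suppose first that $G_2=1$. Let $Z$ be the closure of a component of
$S_{s\tau}$, and let $x,x'\in Z\cap S_\tau$. The shtuka at a geometric generic
point of $Z$ is isomorphic to the fiber of $\cE$ at some point of $Y_s$. That
point is not defined over $k$, because basic leaves are finite. After lifting
to $S_\infty$ we therefore obtain an element $\phi\in\Phi(\cE_F)$. Specialize
$\phi$ along valuations centered at $x$ and at $x'$. Their centers on $Y_s$ have
the form $jI$ and $j'I$ with $j,j'\in P_o$. Then $j^{-1}\phi$ and $j'^{-1}\phi$
give points of $\Phi(\tau)$ which lie above $x$ and $x'$, and which are in the
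same $P_o$-orbit. As $\Phi(\tau)/(H_0\times\Gamma_\tau)=S_\tau(k)$,
transitivity follows from Lemma \ref{lemskeleton}.

If $G_2\ne1$, then $G'$ has a compact real factor, so $\sS_\KK$ is projective.
The $G_2$-component of the shtuka is a $G_2(\Z_p)$-torsor on $S$, and we claim
that it is connected. Its pushout to $G_2^{\mathrm{ad}}(\Z_p)$ is the special
fiber of a torsor on $\sS_\KK$, namely the $G_2^{\mathrm{ad}}$-aperture, whose
generic fiber is induced by the canonical local system. Since $\sS_\KK$ is
smooth and proper, the two geometric fibers have the same monodromy group. By
strong approximation this group contains the image of $G_2(\Z_p)$. The claim
follows, as $G_2(\Z_p)$ is perfect. Let $S'$ be the quotient of our torsor by
$U_2$. Then $\Phi(\tau)/(H_0\times\Gamma_1\times U_2)=S'_\tau(k)$, and the
previous paragraph applies with $S'$ in place of $S$.
\end{proof}

\subsection{The stabilizer of a special point}\label{ssspecial}

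The use of stabilizers of special points in questions of this kind goes back to
Hida \cite{Hida}.

\begin{lemma}\label{lemspecial}
For some basic $b$, the set $Q(b)$ has an isolated point.
\end{lemma}

\begin{proof}
Let $T$ be the torus chosen in Section \ref{sshecke}. The component of the
complex Shimura variety which corresponds to $S$ contains a special point
$[h,g]$ such that $h$ factors through $T_\R$. The $p$-adic Galois representation
at this point takes values in a conjugate of $T(\Q_p)$. It is locally algebraic
by the reciprocity law, and so is potentially crystalline. Hence the point has
good reduction $x\in S_\infty(k)$. The isocrystal $b$ of $x$ is obtained from
this representation by applying $D_{\mathrm{cris}}$ \cite{BS}, and so it admits
a reduction to $T$. Its Newton cocharacter is then defined over $\Q_p$. Since
$T'$ is anisotropic over $\Q_p$, this cocharacter is central, and $b$ is basic.

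Let $\Xi=\{t\in T'(\Q): g^{-1}tg\in\KK^HH\}$. As
$T'(\Q)\backslash T'(\A_f)$ is compact, the $\ell$-adic valuations of the
elements of $\Xi$ span the rational cocharacters of $T'$ which lie in the factor
$H$. The Galois group of $\Q$ permutes the absolutely simple factors of $G'$
transitively, so $\Xi$ is Zariski dense in $T'$. For $t\in\Xi$, the
$H$-component of $g^{-1}tg$ fixes $[h,g]$ in the tower. It acts on the fiber of
the $p$-adic local system by $(g^{-1}tg)_p^{\pm1}$, the sign depending only on
conventions. By the crystalline comparison, the Zariski closure $\mathsf G$ of
the image of $\Delta_x$ in $J$ therefore contains a maximal torus of $J$.

Now $\Delta_x$ is a lattice in $H$, which has rank at least two. By Margulis's
arithmeticity and superrigidity theorems \cite[Ch.\ VIII, IX]{Mar}, it is
commensurable with an $S$-arithmetic subgroup of a form of $H$ over a number
field. Moreover, each of its representations in characteristic zero agrees, on
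a subgroup of finite index, with an algebraic representation of the restriction
of scalars of that form to $\Q$. So $\mathsf G^\circ$ is semisimple, and its
absolutely simple factors have the type of $H$, as do those of $J$. Having the
same rank as $J$, it has the same dimension. Thus $\Delta_x$ has Zariski dense
image in $J$. The Lie algebra of the compact group $\overline\Delta_x$ is then
an ideal of $\Lie J$ with nonzero projection to each simple factor. Hence
$\overline\Delta_x$ is open in $\Gamma_b$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lembasic}]
By Lemma \ref{lemreduce} we may take $b=\tau$, and by Lemma \ref{lemspecial}
the set $Q(\tau)$ has an isolated point. The actions of Lemma \ref{lemaction}
induce a transitive group of homeomorphisms of $Q(\tau)$. So every point is
isolated, and $Q(\tau)$ is finite. Choose $U_2$ so that it acts trivially. The
action of $I$ on $Q(\tau)$ extends to every $P_o$, either through $\Gamma_1$ or
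by Lemma \ref{lemaction}. By Lemma \ref{lemparahoric}, all these extensions are
trivial, and so $\Gamma_1$ also acts trivially. The transitive group of Lemma
\ref{lemaction} thus acts trivially on $Q(\tau)$.
\end{proof}

\section{Main result}

We now let $b$ be arbitrary, and prove Theorem \ref{thmain} in the following
form.

\begin{theorem}\label{thigusa}
If $b$ is not basic and $n\ge n_0$, then $\Ig_{b,n}$ is nonempty and connected.
\end{theorem}

Fix $n\ge n_0$. Let $\cO$ be the normalization of $\cB_n$ in
$B\Aut_n(b)^\circ$. It is a normal stack, finite over $\cB_n$, and it contains
$B\Aut_n(b)^\circ$ as a dense open substack. Set
\[
Z=S\times_{\cB_n}\cO .
\]
This is a Hecke variety, smooth over $\cO$, in which $\Ig_{b,n}$ is open and
dense. So it suffices to show that $Z$ is nonempty and connected.

Three lemmas accomplish this. Lemma \ref{lemlocal} is a local statement which
does not involve $S$. Lemma \ref{lemtransitive} combines it with Lemma
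\ref{lembasic} to show that $H$ permutes the components of $Z_\infty$
transitively. Lemma \ref{lemstable} shows that $H$ fixes them.

\begin{lemma}\label{lemlocal}
The closed subset $\cO^\bas\subset|\cO|$ of basic points is nonempty and
connected.
\end{lemma}

For elliptic curves this follows from Igusa's theorem that his tower is totally
ramified at a supersingular point. In general we parametrize the degenerations
of $b$ by an analytic space.

Let $(R,R^+)$ be an affinoid perfectoid $k$-algebra with pseudo-uniformizer
$\varpi$. Let $\cY$ be the complement of $\{p=[\varpi]=0\}$ in $\Spa W(R^+)$.
It is covered by $\cY_{[0,\infty)}=\{[\varpi]\ne0\}$ and
$\cY_{(0,\infty]}=\{p\ne0\}$. Let $\cN(R,R^+)$ be the set of isomorphism classes
of the following data: a $G$-torsor on $\cY_{[0,\infty)}$; a Frobenius structure
on it, which is an isomorphism away from $p=0$ and is meromorphic along $p=0$;
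and an isomorphism between its completion along $p=0$, which lives over $W(R)$,
and the constant object $b$. Removing the divisor $p=0$ gives a $G$-bundle on
the Fargues--Fontaine curve, and so a map $\cN\to\Bun_G$. Let $\cN^\bas$ be the
preimage of the semistable locus.

\begin{sublemma}\label{subchart}
Let $U$ be an open subgroup of $\{g\in G(W):gb\sigma(g)^{-1}=b\}$. Then
$|\cN^\bas|/U$ is nonempty and connected.
\end{sublemma}

\begin{proof}
Gleason, Ivanov and Zillinger \cite{GIZ} prove that the stack of meromorphic
$G$-bundles whose isocrystal over $W(R)[1/p]$ has class $b$ is the chart
$\mathcal M_b$ of Fargues and Scholze, compatibly with the maps to $\Bun_G$ and
to the classifying stack of the $\sigma$-centralizer of $b$. Trivialize this
isocrystal, and glue in the standard lattice by the Beauville--Laszlo lemma.
This identifies $\cN$ with the cover $\widetilde{\mathcal M}_b$ of
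\cite[\S V.3]{FS}.

Hence $[\cN/U]$ is connected \cite[Prop.\ V.4.2]{FS}. It is cohomologically
smooth over $\Bun_G$, and meets only finitely many Newton strata
\cite[Thm.\ V.3.7]{FS}. We conclude by counting dimensions, as Gleason and
Louren\c{c}o \cite{GL} do for period domains. The stack $\Bun_G$ is
cohomologically smooth of dimension zero, and its stratum
$i\colon\Bun_G^{b'}\to\Bun_G$ is cohomologically smooth of dimension $-e(b')$
\cite[Thm.\ IV.1.19, Prop.\ IV.1.22]{FS}. So $i^!\F_\ell$ is concentrated in
degree $2e(b')$, and the same holds after smooth pullback to $[\cN/U]$. If $b'$
is not basic, this degree is at least two. Removing the non-basic strata one
closed stratum at a time therefore does not change
$H^0([\cN/U],\F_\ell)=\F_\ell$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemlocal}]
We construct a continuous map $\mathrm{sp}\colon|\cN^\bas|\to\cO^\bas$. Products
of points, that is, pairs $(R,R^+)$ in which $R^+$ is a product of open bounded
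valuation subrings of algebraically closed perfectoid fields, form a basis of
the v-topology. So it suffices to define $\mathrm{sp}$ functorially on these.

Take a point of $\cN^\bas$ over such a pair. Its $G$-bundle is isomorphic to the
one defined by $\tau$ \cite[Thm.\ III.4.5]{FS}. Use an isomorphism to glue our
torsor to the constant object $\tau$ on $\cY_{(0,\infty]}$. The result does not
depend on the isomorphism, because automorphisms of a basic bundle are
continuous functions with values in the $\sigma$-centralizer, and these extend
over $\cY_{(0,\infty]}$. For a product of points, $G$-torsors on $\cY$ and their
morphisms extend uniquely to $W(R^+)$, by theorems of Kedlaya and Ansch\"utz
\cite{Ked,Ans}. We get a torsor with Frobenius over $W(R^+)$. It is identified
with $b$ over $R$, and its isocrystal over $\bar R=R^+/R^{\circ\circ}$ is
$\tau$.

Since $\mu$ is minuscule and $\Spec R$ is dense in $\Spec R^+$, the relative
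position is $\mu$ everywhere. Since $R^+$ is integrally closed in $R$, the
trivialization of the determinant extends from $R$ to $R^+$. We thus have a map
$\Spec R^+\to\cB_n$, together with a lift to $B\Aut_n(b)^\circ$ over $R$. As
$\cO$ is finite over $\cB_n$, the lift extends to a map $\Spec R^+\to\cO$.
Define $\mathrm{sp}$ to be the composite
\[
|\Spa(R,R^+)|\longrightarrow|\Spec\bar R|\longrightarrow\cO^\bas .
\]
This map is invariant under the kernel of $\Gamma_b\to\pi_0(\Aut_n(b))$. It is
also invariant under the $\Z_p$-points of the center of $G$, which act trivially
on $\cN$. Together these generate an open subgroup $U$ as in Sublemma
\ref{subchart}. So the image of $\mathrm{sp}$ is nonempty and connected.

It remains to show that the image contains every $k$-point $\xi$ of $\cO^\bas$.
Choose a map $\Spec k[\![t]\!]\to\cO$ with closed point $\xi$ and generic point
in $B\Aut_n(b)^\circ$. Let $V$ be the valuation ring of the completed algebraic
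closure $F$ of $k(\!(t)\!)$. The resulting point of $\cB_n(V)$ is represented by
$g\mu(p)$ with $g\in G'(W_n(V))$. For some pseudo-uniformizer $\varpi$, the
element $g$ is congruent modulo $[\varpi]$ to an element of $G'(W_n(k))$. By
smoothness we may lift $g$ to $G'(W(V))$ so that it is congruent modulo
$[\varpi]$ to some $g_0\in K$. Put $b'=g\mu(p)$ and $b_0=g_0\mu(p)$. By Lemma
\ref{lemtrunc}(a) and (c), there is an isomorphism $b'\cong b$ over $F$ which
induces the given lift to $B\Aut_n(b)^\circ$. This defines a point of
$\cN(F,V)$. As in Dwork's trick, the products
\[
b'\sigma(b')\cdots\sigma^m(b')\,\bigl(b_0\sigma(b_0)\cdots\sigma^m(b_0)\bigr)^{-1}
\]
converge on $\cY_{(0,\infty]}$ to an isomorphism between $b'$ and the constant
basic object $b_0$. So our point lies in $\cN^\bas$, the shtuka over $V$
attached to it above is $b'$, and its image under $\mathrm{sp}$ is $\xi$.
\end{proof}

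\begin{lemma}\label{lemtransitive}
The scheme $Z$ is nonempty, $H$ acts transitively on $\pi_0(Z_\infty)$, and
every component of $Z_\infty$ contains a basic point.
\end{lemma}

\begin{proof}
Let $\xi\in\cO^\bas$ be a $k$-point, lying over the shtuka $b'$. The fiber of
$Z_\infty$ over $\xi$ is $\Spec k\times_{\cB_n}S_\infty$. By Lemma
\ref{lemtrunc}, its set of components is the quotient of $\Phi(b')$ by an open
subgroup of $\Gamma_{b'}$. By Lemma \ref{lembasic} this set is a single
$H$-orbit. In particular the image of $Z$ contains $\cO^\bas$, and $Z$ is
nonempty.

The orbits of $H$ on $\pi_0(Z_\infty)$ give a decomposition
$Z=Z_1\sqcup\dots\sqcup Z_r$ into Hecke varieties. Let $\Omega_i\subset\cO$ be
the image of $Z_i$, which is open. We claim that $\Omega_i$ meets $\cO^\bas$.
Choose a $k$-point $\xi$ which is closed in $\Omega_i$, and let $b'$ be its
shtuka. The preimage in $Z_i$ of the residual gerbe at $\xi$ is a Hecke variety
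lying over $C_{b'}$. Its dimension is $\dim C_{b'}=e(b')$, because $Z_i\to\cO$ is
smooth of relative dimension $d$ and $\cO\to\cB_n$ is finite. By Lemma
\ref{lemproper}(a), $e(b')=0$, which proves the claim.

The nonempty open sets $\Omega_i\cap\cO^\bas$ cover $\cO^\bas$. By the first
paragraph they are pairwise disjoint. Lemma \ref{lemlocal} now gives $r=1$.
\end{proof}

\begin{lemma}\label{lemstable}
If $b$ is not basic, then each component of $Z_\infty$ is stable under $H$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{lemdichotomy}, the stabilizer $\Delta$ of a component
$Z^0$ is a cocompact lattice, and so is finitely generated. Since $\Delta$ meets
a small open subgroup of $H$ trivially, $Z^0$ is of finite type, and its closure
in $Z^*_\infty$ is projective. The group $\Delta$ acts on the sections of a very
ample power of $\omega$ on this closure. A finitely generated linear group over
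$\overline\F_p$ is finite, so a subgroup $\Delta'\subset\Delta$ of finite index
acts trivially on $Z^0$.

Let $V\subset F$ be as in the proof of Lemma \ref{lemlocal}. By Lemma
\ref{lemtransitive}, there is a $V$-point of $Z^0$ whose generic point lies over
$C_b$ and whose closed point lies over a basic point $x\in S_\infty(k)$. Then
$\Delta'$ acts on the corresponding shtuka $\cE$ over $V$. The group $\Aut(\cE)$
is a closed subgroup of $\Aut(\cE_F)\cong\Gamma_b$, and it maps continuously to
$\Aut(\cE_x)$. The lattice $\Delta'$ has finite index in $\Delta_x$, so by Lemma
\ref{lembasic} this map has open image. Therefore $\dim\Gamma_b\ge\dim G'$. But
$\dim\Gamma_b$ is the multiplicity of the slope zero in $\Ad(b)\sigma$, so $b$ is
basic.
\end{proof}

Theorem \ref{thigusa} follows from Lemmas \ref{lemtransitive} and
\ref{lemstable}. Since $C_b$ is smooth and
$\Gamma_b=\varprojlim\pi_0(\Aut_n(b))$, Theorem \ref{thmain} follows as well.

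\section{Hecke orbits and Ekedahl--Oort strata}

A coarse leaf may have several components inside $S$; see \cite{vHX} for an
example. To pass between them we let the trivialization of the determinant
vary.

\begin{proof}[Proof of Theorem \ref{thhecke}]
(a) At infinite level, the set of geometric components of the Shimura variety
is $\Pi=D(\Q)^\dagger\backslash D(\A_f)$, where $D(\Q)^\dagger$ is the
intersection of $D(\Q)$ with an open subgroup of $D(\R)$. For the torus $D$,
\'etale realization turns a trivialization of the aperture into a full level
structure at $p$. With Lemma \ref{lemcompact}(a), this identifies the set of
pairs consisting of a component $S$ and a trivialization of its determinant with
$\Pi/\det\KK^p$, compatibly with the prime-to-$p$ Hecke operators.

By Lang's theorem for $D$, a coarse leaf is defined by some $b\in K\mu(p)K$. It
is the union of the leaves $C_b$ attached to all such pairs. The leaf attached
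to a pair does not change if we multiply the trivialization by the determinant
of a central element of $G(\Z_p)$. So it depends only on the image of the pair
in a quotient of $\Pi$ by a compact open subgroup of $D(\A_f)$, and this
quotient is finite. Now $D$ splits over cyclic extensions of $\Q_p$ and of $\R$,
so $D(\Q)$ is dense in $D(\Q_p)\times D(\R)$. Moreover, $G(\A_f^p)$ maps onto
$D(\A_f^p)$. Hence the Hecke orbit of $x$ meets each of these finitely many
leaves $C_b$. If $b$ is not basic, each is irreducible by Theorem \ref{thmain}.
If $b$ is basic, each lies in a single Hecke orbit by Lemma \ref{lembasic}.

(b) The stratum of $w$ in $\cB_{n_0}$ is irreducible, being the image of
$\cI w\cI$. By hypothesis its non-basic points form a nonempty open subset. The
map from $S_w$ to this stratum is open, so any two nonempty open subsets of
$S_w$ meet a common non-basic leaf. That leaf is irreducible, so the two subsets
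intersect.
\end{proof}

\appendix

\section{Parahoric subgroups}

We keep the notation of Section \ref{ssparahoric}. Since $G'$ is not of type
$A$, no orbit $o$ contains a whole component of the affine Dynkin diagram. The
groups $P_o$ are the parahoric subgroups of $J_1$ which are minimal among those
properly containing the Iwahori subgroup $I$.

\begin{lemma}\label{lemparahoric}
Let $I$ act continuously on a finite set, and suppose that for each $o$ the
action extends to $P_o$. Then every such extension is trivial.
\end{lemma}

\begin{proof}
Let $I'\subset I$ be the kernel of the action; it is open. Suppose that
$\gamma\in I$, that $j\in J_1$, and that $j^{-1}\gamma j\in I$. Then $\gamma$
fixes the base chamber of the building and its translate by $j$, and so it fixes
a minimal gallery between them. We can therefore write $j=j_1\cdots j_m$, with
each $j_i$ in some $P_o$, so that all the elements
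$\gamma_i=(j_1\cdots j_i)^{-1}\gamma(j_1\cdots j_i)$ lie in $I$. Consecutive
$\gamma_i$ are conjugate in some $P_o$. Hence $\gamma\in I'$ if and only if
$j^{-1}\gamma j\in I'$. A unipotent element has conjugates which tend to $1$, so
$I'$ contains all unipotent elements of $I$.

Next we show that $I'$ contains the pro-$p$ radical $I^+$ of $I$. We check this
on the first graded piece and propagate by commutators, as is done for division
algebras in \cite[\S3.2]{AN}. Filter the pro-unipotent radical of $\cI_1$ by the
height of affine roots. The graded Lie algebra is a direct sum of copies of
\[
\mathfrak n\oplus t\mathfrak g\oplus t^2\mathfrak g\oplus\cdots,
\]
where $\mathfrak g$ is the Lie algebra over $k$ of an absolutely simple factor
and $\mathfrak n$ is spanned by its positive root spaces. Since $p\ge5$ and the
type is not $A$, the Lie algebra $\mathfrak g$ is simple and $\mathfrak n$ is
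generated by the simple root vectors. Therefore $t\mathfrak g$ is generated
under $\mathfrak n$ by its lowest root vector, and the graded Lie algebra is
generated in degree one. By Lang's theorem, the graded Lie algebra of $I^+$ is
an $\F_p$-form of it, and so is also generated in degree one.

The degree one piece is a direct sum indexed by the orbits $o$. The gradients of
the simple affine roots in $o$ are linearly independent, so some
$\varphi_\tau$-invariant cocharacter of $T_0\cap G_1$ is positive on all of
them. This cocharacter defines a $\varphi_\tau$-stable unipotent subgroup. Apply
Lang's theorem to its intersection with the second step of the filtration. We
find that each element of the summand indexed by $o$ lifts to a unipotent
element of $I^+$. Thus $I'\supset I^+$.

Finally, let $\mathsf L_o$ be the simply connected cover of the derived group of
the reductive quotient of $P_o$. The group $\mathsf L_o(\F_p)$ is generated by
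its unipotent elements, so its image acts trivially. We have
$I/I^+=\mathsf T(\F_p)$ for a torus $\mathsf T$ whose cocharacter lattice is the
coroot lattice. This lattice is spanned by the coroots of the various
$\mathsf L_o$. So the product of their maximal tori maps onto $\mathsf T$ with
connected kernel, and hence is surjective on $\F_p$-points. Therefore $I'=I$.
Each $P_o$ is generated by conjugates of $I$, and so acts trivially.
\end{proof}

\end{document}
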